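# Multiple-Source Multiple-Sink Maximum Flow in Directed Planar Graphs in $O(n\log n)$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $O(n\log n)$-time algorithm for maximum flow in a directed planar graph with real capacities and arbitrarily many sources and sinks. The best previous bound was $O(n\log^3 n/(\log\log n)^2)$. The new bound matches the best one known for a single source and a single sink. We also obtain $O(n\log n)$-time algorithms for maximum matching in bipartite planar graphs and for shortest paths with negative lengths in planar graphs.

## 1. Introduction

We are given an $n$-vertex directed planar graph with nonnegative arc capacities and disjoint sets $S$ and $T$ of sources and sinks. We want a maximum flow from $S$ to $T$. The usual reduction to one source and one sink destroys planarity.

### Previous results

Miller and Naor [14] studied the problem and solved special cases. Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen [2] gave the first near-linear algorithm, with running time $O(n\log^3 n)$. Gawrychowski and Karczmarz [8] improved this to $O(n\log^3 n/(\log\log n)^2)$ by speeding up the Dijkstra implementation of Fakcharoenphol and Rao [7]. To our knowledge, this is the best previous bound both for this problem and for maximum matching in bipartite planar graphs.

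For polynomially bounded integer capacities, interior-point methods give $n^{1+o(1)}$ time [3] and $n\log^{O(1)}n$ time [5]. Neither is known to improve on [8]. For one source and one sink, the best bound is $O(n\log n)$, due to Borradaile and Klein [1]; see also Erickson [6].

Planar shortest paths with negative lengths is dual to the problem of routing prescribed supplies and demands [14]. Its best previous bound is $O(n\log^2 n/\log\log n)$, due to Mozes and Wulff-Nilsen [15], following [7, 11].

### New results

**Theorem 1.** A maximum flow and a minimum cut in an $n$-vertex directed planar graph with nonnegative real capacities and any number of sources and sinks can be computed deterministically in $O(n\log n)$ time. If the capacities are integers, so is the flow.

**Corollary 2.** The following can be computed deterministically in $O(n\log n)$ time:

- (a) a maximum matching in a bipartite planar graph;
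- (b) in a directed planar graph with real arc lengths, either a negative cycle or the distances from a given vertex.

Capacities and lengths are only added, subtracted and compared, at unit cost. We assume that the input has $O(n)$ arcs. The algorithms use $O(n\log n)$ space.

### Method and credit

We delete the edges of the graph one at a time, keeping the remainder connected. When a vertex loses its last edge, we correct its imbalance as far as possible. This requires just two distances in the dual graph, and one pass suffices (Section 3).

To supply these distances, we keep a distance table for every face of the remaining graph. The main new ingredient is that faces of total boundary length $B$ can be merged in $O(B^2)$ time, with no logarithmic factor (Section 4). This holds even though the new dual lengths may be negative and are chosen adaptively. A separator decomposition then gives an order of merges with $\sum B^2=O(n\log n)$ (Section 5).

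Several ideas come from earlier work.

- Representing planar flows by dual potentials is due to Hassin [9] and Miller and Naor [14].
- Pushing the imbalance of each vertex towards the unprocessed vertices is done along a separator in [2], following Johnson and Venkatesan [10]. We do it in the whole graph.
- The crossing (Monge) inequality for boundary distances is standard; see [7].
- Das, Probst Gutenberg and Wulff-Nilsen [4] store the rows of a changing distance table as intervals, each labelled by the last update that improved it. Their structure has polylogarithmic overhead. We arrange for all updates to occur at corners of the table, where stacks and a monotone scan suffice.
- Elimination followed by back-substitution is the pattern of nested dissection [12].

## 2. Preliminaries

Each edge has two opposite *darts* $d$ and $\bar d$, and each dart has a capacity $c(d)\ge 0$. An input arc is an edge whose reverse dart has capacity $0$.

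An *assignment* is a real function $f$ on darts with $f(\bar d)=-f(d)$. Its net outflow at $v$ is
$$\operatorname{out}_f(v)=\sum_{\operatorname{tail}(d)=v}f(d).$$
It is a *pseudoflow* if $f\le c$. It is a *flow* if, in addition, $\operatorname{out}_f$ vanishes outside $S\cup T$. The value of a flow is $\sum_{v\in S}\operatorname{out}_f(v)$.

A dart is *residual* if $f(d)<c(d)$, and a path is residual if all its darts are. A vertex set is *saturated* if no dart leaving it is residual.

Given targets $b:V\to\mathbb R$, we say that $v$ has *excess* if $\operatorname{out}_f(v)<b(v)$ and *deficit* if $\operatorname{out}_f(v)>b(v)$. Sections 3–5 prove the following theorem, and Section 6 derives our results from it.

**Theorem 3.** Given a planar multigraph $G$ of size $O(n)$, capacities $c\ge0$ and arbitrary targets $b$, one can compute in $O(n\log n)$ time a pseudoflow with no residual path from a vertex with excess to a vertex with deficit.

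### Normalization

We may assume that $G$ is a simple plane triangulation with $n\ge4$ vertices. To achieve this in linear time, discard loops and combine parallel edges by adding capacities in each direction. Add vertices with target $0$ if needed. Then embed the graph and triangulate it with edges of capacity $0$ in both directions.

A pseudoflow on a combined edge can be split among the original edges within their capacities. If a combined dart is not residual, none of its constituents is. So undoing the normalization creates no residual path.

### Duality

Let $H$ be the dual of $G$. We call its vertices *nodes*; they are the triangles of $G$. The graph $H$ is simple, cubic and 3-connected, and has $2n-4$ nodes.

Let $t(d)$ be the triangle to the left of dart $d$, and let $d^*$ be the arc of $H$ from $t(d)$ to $t(\bar d)$. For a node set $X$, let $\delta X$ be the set of edges of $H$ with exactly one end in $X$. Call $X$ a *disc* if both $X$ and its complement are nonempty and connected in $H$.

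We use the following standard facts.

**(D1)** If $X$ is a disc, the edges of $G$ dual to $\delta X$ form a simple cycle. Every simple cycle of $H$, with either orientation, equals $\{d^*: d\text{ leaves }Z\}$ for some $Z\subseteq V(G)$.

**(D2)** In any connected plane multigraph, an assignment has zero net outflow everywhere if and only if it has the form $d\mapsto\varphi(t(\bar d))-\varphi(t(d))$ for a function $\varphi$ on the faces. Here $t(d)$ is the face to the left of $d$.

We also use two published algorithms.

**Separators [13].** In an $N$-vertex planar graph with nonnegative vertex weights, one can find in $O(N)$ time a set of at most $\sqrt{8N}$ vertices whose removal leaves components each having at most $2/3$ of the total weight.

**Cycle cancelling [16].** Given nonnegative values on the $m$ arcs of an $n$-vertex digraph, one can in $O(m\log n)$ time decrease them along directed cycles, keeping them nonnegative, until the arcs with positive values form an acyclic graph. Integrality is preserved.

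## 3. Dismantling the graph

We maintain a connected plane subgraph $R$ of $G$, initially $G$ itself, and delete its edges one at a time. When an edge is deleted, we permanently fix values $g(d)=-g(\bar d)$ on its darts. These values need not respect capacities. The dual arc of a deleted dart $d$ gets length
$$\ell(d)=c(d)-g(d).$$

Let $H_R$ consist of all nodes of $H$ and the dual arcs of all deleted darts. We write $\operatorname{dist}$ for distance in the current $H_R$.

Two triangles lie in the same face of $R$ exactly when they lie in the same component of $H_R$. We identify each face of $R$ with this set of nodes. Distances within a face are finite.

The *ports* of a face $X$ are the darts $h$ of $R$ with $t(h)\in X$. Since $R$ is connected, they form a single closed boundary walk, which orders them cyclically. Both darts of a bridge of $R$ are ports of the same face.

There are two kinds of *step*. Both keep $R$ connected.

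**Join.** Delete an edge whose two darts are ports of different faces, and set $g=0$ on it.

**Prune.** Delete a vertex $v$ of degree one in $R$, together with its edge. Let $d$ be the dart of that edge leaving $v$, and put $p=t(d)$ and $q=t(\bar d)$. These nodes lie in the same face. Using the distances before the step, put
$$\mathrm{lo}=-c(\bar d)-\operatorname{dist}(p,q),\qquad \mathrm{hi}=c(d)+\operatorname{dist}(q,p),$$
$$y=b(v)-\sum_{\operatorname{tail}(e)=v,\ e\ne d}g(e).$$
The sum is over darts of $G$, all of which have already been deleted. Set $g(d)$ to the point of $[\mathrm{lo},\mathrm{hi}]$ closest to $y$.

**Lemma 4.** The graph $H_R$ never has a negative cycle, and $\mathrm{lo}\le\mathrm{hi}$ at every prune.

*Proof.* We use induction on the steps. The two arcs of one edge have total length $c(d)+c(\bar d)\ge0$. A join adds a bridge to $H_R$, so it creates no other simple directed cycle.

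At a prune,
$$\mathrm{hi}-\mathrm{lo}=c(d)+c(\bar d)+\operatorname{dist}(p,q)+\operatorname{dist}(q,p)\ge0.$$
Apart from the cycle formed by the two new arcs, a new simple directed cycle consists of one new arc and an old path. Its length is nonnegative because
$$\ell(d)+\operatorname{dist}(q,p)=\mathrm{hi}-g(d)\ge0,\qquad \ell(\bar d)+\operatorname{dist}(p,q)=g(d)-\mathrm{lo}\ge0. \tag{1}$$
∎

A *dismantling* is a sequence of steps that reduces $R$ to a single vertex. At its end, $H_R=H$. Every dismantling solves the problem of Theorem 3.

**Lemma 5.** After a dismantling, let $\varphi$ give the distances in $H$ from any fixed node, and set
$$f(d)=g(d)+\varphi(t(\bar d))-\varphi(t(d)).$$
Then $f$ is a pseudoflow with no residual path from a vertex with excess to a vertex with deficit.

*Proof.* The triangle inequality gives $f(d)\le g(d)+\ell(d)=c(d)$. By (D2), $\operatorname{out}_f=\operatorname{out}_g$.

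Consider the step that prunes $v$, in the notation above, and let $R'$ be the graph remaining just after it. We have $\operatorname{out}_f(v)-b(v)=g(d)-y$.

Suppose $v$ has excess. Then $g(d)<y$, so $g(d)=\mathrm{hi}$. By (1), the arc $d^*$ and a simple shortest $q$-to-$p$ path from before the step form a simple cycle $\Gamma$ of length zero. By (D1), $\Gamma=\{e^*:e\text{ leaves }Z\}$ for some vertex set $Z$. The potentials cancel around $\Gamma$, so
$$\sum_{e\text{ leaves }Z}\bigl(c(e)-f(e)\bigr)=\sum_{e\text{ leaves }Z}\ell(e)=0.$$
Each term on the left is nonnegative, so $Z$ is saturated.

The dart $d$ leaves $Z$, so $v\in Z$ and $\operatorname{head}(d)\notin Z$. The graph $R'$ is connected and contains $\operatorname{head}(d)$. It has no edge crossing the cut, because all edges dual to $\Gamma$ have been deleted. Hence $R'$ is disjoint from $Z$, and no residual path leads from $v$ to a vertex of $R'$.

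Suppose instead that $v$ has deficit. Then $g(d)=\mathrm{lo}$. The same argument with $\bar d$ gives a saturated set that contains all vertices of $R'$ but not $v$. So no residual path leads from a vertex of $R'$ to $v$.

Finally, let $u$ have excess and $v$ have deficit. One of the two is pruned while the other is still in $R$. The corresponding case above rules out a residual path from $u$ to $v$. ∎

To compute $\varphi$, we save some distances at each step. Let $p,q$ be the ends of the dual edge added by the step, and let $X$ be the face containing them just after it. The *record* of the step lists $\operatorname{dist}(t(h),p)$ and $\operatorname{dist}(t(h),q)$ for all ports $h$ of $X$, measured just after the step. The last step leaves no ports, and its record is $\operatorname{dist}(p,q)$.

**Lemma 6.** Given the records of a dismantling, the final distances from one node of $H$ can be computed in time linear in the total size of the records.

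*Proof.* Let $s$ be the node $p$ of the last step, and let $\varphi$ denote the final distances from $s$. The last record gives $\varphi$ at both nodes of the last step.

Process the other steps in reverse order. For $z\in\{p,q\}$ we claim that
$$\varphi(z)=\min_{h\text{ a port of }X}\bigl(\varphi(t(h))+\operatorname{dist}(t(h),z)\bigr), \tag{2}$$
where $R$, $X$ and $\operatorname{dist}$ refer to the moment just after the step.

The inequality $\le$ is the triangle inequality. For the converse, take a shortest $s$-to-$z$ path in $H$, and let $u\in X$ be the first node of its longest suffix contained in $H_R$. Either $u=s$, or the path enters $u$ by an arc not yet in $H_R$. In both cases $u$ is an end of the dual of an edge of $R$. Thus $u=t(h)$ for a port $h$ of $X$, which proves (2).

Each $t(h)$ in (2) is one of the two nodes of a later step, so its value is already known. Every node of $H$ occurs in some step. ∎

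## 4. Merging faces in quadratic time

Let $h_1,\dots,h_m$ be the ports of a face in cyclic order, starting anywhere. The *table* of the face consists of this list and the matrix
$$D(i,j)=\operatorname{dist}(t(h_i),t(h_j)).$$

**Lemma 7 (crossing inequality).** Let $i\le j\le k\le l$, $\{u,v\}=\{i,k\}$ and $\{u',v'\}=\{j,l\}$. Then
$$D(u,v)+D(u',v')\ge D(u,v')+D(u',v).$$

*Proof.* Take shortest paths realizing the two terms on the left. We claim that they share a node. If two of $i,j,k,l$ coincide, the paths share an endpoint.

Otherwise, cut the face open along its boundary walk. Since $R$ is connected, this gives a closed topological disc whose sides are $h_1,\dots,h_m$ in order. Extend each path at both ends, from $t(h)$ along half of the dual edge $h^*$ to the side $h$. The two curves have alternating ends on the boundary, so they meet. Since $H$ is plane, they share a node.

Exchange the suffixes of the two paths at a common node. This gives walks for the two terms on the right, with the same total length. By Lemma 4, no walk is shorter than the distance between its ends. ∎

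### 4.1 The effect of a prune

Suppose $h_m=\bar h_1$. The boundary walk turns back at $\operatorname{tail}(h_1)$, so this vertex has degree one in $R$. We can prune it with $d=h_1$. The two distances needed are $D(1,m)$ and $D(m,1)$.

The step adds an arc from $t(h_m)$ to $t(h_1)$ of length $w=\ell(h_m)$, and the opposite arc of length $w'=\ell(h_1)$. By (1),
$$w+D(1,m)\ge0,\qquad w'+D(m,1)\ge0. \tag{3}$$
A simple path uses at most one of the new arcs. By Lemma 4, the new distances are therefore
$$D'(i,j)=\min\bigl\{D(i,j),\ \ D(i,m)+w+D(1,j),\ \ D(i,1)+w'+D(m,j)\bigr\}. \tag{4}$$

The entries improved by the second term form a staircase in the lower left corner of the matrix.

**Lemma 8.** There are integers $0=k_1\le k_2\le\dots\le k_m$ with $k_i<i$ such that
$$D(i,m)+w+D(1,j)<D(i,j)\iff j\le k_i.$$

*Proof.* Put $\gamma(i,j)=D(i,j)-D(i,m)-w-D(1,j)$. We apply Lemma 7 three times.

For $1\le i\le j\le m$,
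$$D(1,j)+D(i,m)\ge D(1,m)+D(i,j).$$
With (3), this gives $\gamma(i,j)\le-w-D(1,m)\le0$.

For $1\le j'\le j\le i$,
$$D(1,j)+D(i,j')\ge D(1,j')+D(i,j),$$
so $\gamma(i,j')\ge\gamma(i,j)$.

For $j\le i\le i'\le m$,
$$D(i',j)+D(i,m)\ge D(i',m)+D(i,j),$$
so $\gamma(i',j)\ge\gamma(i,j)$.

By the first two facts, the positive entries in row $i$ of $\gamma$ form a prefix of length less than $i$. By the third, these lengths are nondecreasing in $i$. ∎

Lemma 7 and (3) are invariant under reversing the indices and exchanging $w$ with $w'$. So the third term of (4) satisfies the mirror image of Lemma 8. In particular, it improves only entries with $j>i$, whereas the second term improves only entries with $j<i$.

### 4.2 A table made of stacks

We use stacks of numbers with four operations:

- $\mathrm{top}$ returns the top entry.
- $\mathrm{pop}(k)$ removes the top $k$ entries.
- $\mathrm{push}(A,k,\alpha)$ adds the entries $\alpha+A[1],\dots,\alpha+A[k]$, with the first on top. Here $A$ is a pointer to an array that is never modified afterwards.
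- $\mathrm{read}$ lists all entries.

A stack is stored as a list of nonempty *runs*. A run consists of an array pointer, an index interval and an offset $\alpha$. A push creates at most one run. A pop discards whole runs and shortens at most one more.

Each run is discarded at most once, so top, pop and push take $O(1)$ amortized time, independently of $k$. A read takes time linear in the number of entries.

**Lemma 9.** Given the table of a face with at most $B$ ports, any online sequence of $O(B)$ operations of the following kinds can be performed in $O(B^2)$ total time:

- *rotate:* move $h_1$ to the end of the port list;
- *prune:* if $h_m=\bar h_1$, prune $\operatorname{tail}(h_1)$ and output the record of the step.

The bound includes writing out the final table.

*Proof.* The diagonal of $D$ is zero. We store the rest of row $i$ in two stacks, listed here from top to bottom:
$$L_i:\ D(i,1),D(i,2),\dots,D(i,i-1),$$
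$$U_i:\ D(i,m),D(i,m-1),\dots,D(i,i+1).$$
Building the stacks and reading them at the end takes $O(B^2)$ time. We show that each operation takes $O(m)$ amortized time.

*Rotate.* For each $i>1$, move the top entry of $L_i$ to the top of $U_i$. Read row $1$ and rebuild it as the last row, with all its off-diagonal entries in its $L$ stack. Renumber the rows.

*Prune.* Copy rows $1$ and $m$ and columns $1$ and $m$ of $D$ into new arrays. The columns are available at the tops of the stacks. Compute $g(h_1)$, $w$ and $w'$. (The sum defining $y$ is maintained at each vertex, at constant cost per step.)

Let $A[j]=D(1,j)$ be the saved first row. Run the following loop, using the saved values $D(i,m)$.

```
k := 0
for i := 2 to m:
    α := D(i,m) + w
    L_i.pop(k)
    while k < i-1 and L_i.top > α + A[k+1]:
        L_i.pop(1)
        k := k+1
    L_i.push(A, k, α)
```

Assume inductively that iteration $i$ starts with $k=k_{i-1}$. By Lemma 8, $k\le k_i<i$. So the first pop is legal and removes only entries that must be replaced.

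Whenever the while-test inspects the stack, its top is the old entry $D(i,k+1)$. The while-loop therefore ends with $k=k_i$, and the push installs exactly the improved entries. The third term of (4) improves nothing below the diagonal, so $L_i$ now agrees with $D'$.

The counter $k$ never decreases and stays below $m$. The whole loop thus uses $O(m)$ stack operations. The mirror-image loop, using the saved row $m$ and column $1$, updates the stacks $U_i$.

The tops of the stacks now give columns $1$ and $m$ of $D'$, which contain the record. Finally, discard rows $1$ and $m$, pop one entry from each remaining stack, and renumber. The new port list is $h_2,\dots,h_{m-1}$. ∎

### 4.3 The merge procedure

Call a face $X$ *clean* if no edge of $R$ has both of its darts among the ports of $X$. A clean face has exactly $|\delta X|$ ports.

**Lemma 10.** Let $X$ be a disc or all of $V(H)$. Suppose that $X$ is a union of clean faces whose tables are given and which have $B$ ports in total. In $O(B^2)$ time, a procedure $\mathrm{Merge}(X)$ performs steps that make $X$ a single clean face, and outputs their records and the table of $X$. Other faces and their tables are unchanged.

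*Proof.* There are two phases.

*Joining.* Since $X$ is connected, a graph search through the ports orders the given faces as $X_1,\dots,X_r$ so that each $X_i$ with $i>1$ shares an edge of $R$ with $Y=X_1\cup\dots\cup X_{i-1}$. For $i=2,\dots,r$, join at one such edge. Let its darts be $h$ and $\bar h$, with $t(h)\in Y$.

The new dual edge is a bridge of $H_R$. Distances within $Y$ and within $X_i$ do not change. For $u\in Y$ and $u'\in X_i$,
$$\operatorname{dist}(u,u')=\operatorname{dist}(u,t(h))+c(h)+\operatorname{dist}(t(\bar h),u'),$$
and symmetrically in the other direction.

We store these distances in one $B\times B$ array indexed by the original ports. Each entry is filled once, in constant time. Splicing the two port lists and copying the record take $O(B)$ time per join. There are at most $B$ joins, so this phase takes $O(B^2)$ time. Afterwards $X$ is a face and we have its table.

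*Pruning.* Initially all ports are unmarked. While the port list is nonempty, do the following:

1. If $h_m=\bar h_1$, prune.
2. Otherwise, if $h_1$ is unmarked, mark it and rotate.
3. Otherwise, stop.

There are at most $B$ rotations and $B/2$ prunes. By Lemma 9, the phase takes $O(B^2)$ time.

Both operations preserve two properties of the list: the unmarked ports form a prefix, and no marked port $h_i$ with $i>1$ is the reverse of $h_{i-1}$. If the loop stops with a nonempty list, then all ports are marked and $h_m\ne\bar h_1$. So at the end no port is cyclically followed by its reverse.

*Cleanness.* If $X=V(H)$, then $R$ has one face and is a tree. The boundary walk would turn back at any leaf, so $R$ is a single vertex.

If $X$ is a disc, let $W$ be the connected subgraph of $R$ traced by the boundary walk of $X$. Its edges with exactly one side in $X$ are those dual to $\delta X$. By (D1), they form a simple cycle $C$. Its other edges have $X$ on both sides, so they are bridges of $R$. Hence $C$ is the only cycle of $W$.

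If $W\neq C$, then $W$ has a vertex of degree one, and the walk must turn back there. This has been excluded. So $W=C$ and $X$ is clean.

Only edges with both sides in $X$ were deleted, so the other faces are unaffected. ∎

## 5. The order of merges

### 5.1 A decomposition of the dual

Fix a node $\rho$ of $H$. The set $P_0=V(H)\setminus\{\rho\}$ is connected. We build a tree of connected node sets, called *pieces*, with root $P_0$. Singletons are leaves. Write $\beta(P)=|\delta P|$.

For a piece $P$ with $|P|\ge2$, apply the separator theorem to $H[P]$ twice. The first time, give every node weight one. The second time, weight each node by its number of incident edges in $\delta P$. Let $J$ be the union of the two separators, so that $1\le|J|^2\le32|P|$.

The children $P_1,\dots,P_r$ of $P$ are the singletons of $J$ and the components of $H[P]-J$. Define
$$B(P)=\beta(P)+\sum_{i=1}^r\beta(P_i).$$

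**Lemma 11.** The tree can be built in $O(n\log n)$ time. Summed over its non-leaf pieces, $\sum_P\bigl(|P|+B(P)^2\bigr)=O(n\log n)$.

*Proof.* Each child of $P$ has at most $2|P|/3$ nodes, so the depth is $O(\log n)$. Pieces of equal depth are disjoint. Hence $\sum_P|P|=O(n\log n)$, which also bounds the construction time.

Fix a non-leaf piece $P$, and put $\beta=\beta(P)$ and $z=|J|$. Every edge between different children has an end in $J$, so there are at most $3z$ such edges. Together with the choice of the second separator, this gives
$$\sum_i\beta(P_i)\le\beta+6z,\qquad \max_i\beta(P_i)\le\tfrac23\beta+3z.$$
The second bound also covers the singletons of $J$, whose boundary has size $3\le3z$. Multiplying the two bounds, and using $7\beta z\le\beta^2/6+74z^2$, we get
$$\sum_i\beta(P_i)^2\le\tfrac23\beta^2+7\beta z+18z^2\le\tfrac56\beta^2+92z^2.$$

Let $\Sigma$ be the sum of $\beta(P)^2$ over all pieces. Since $\beta(P_0)=3$, summing over the non-leaf pieces gives
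$$\Sigma-9\le\tfrac56\Sigma+92\cdot32\sum_P|P|.$$
Thus $\Sigma=O(n\log n)$. Finally, $B(P)\le2\beta+6z$, so $B(P)^2=O(\beta(P)^2+|P|)$. ∎

### 5.2 Filling holes first

A piece need not be a disc. We deal with this by finishing everything that a piece encloses before working on the piece itself.

The *outside* of a piece $P$ is the component of $H-P$ that contains $\rho$. The other components are its *holes*. Let $\widehat P$ be the union of $P$ and its holes. Every component of $H-P$ is adjacent to the connected set $P$. It follows that $\widehat P$ and each hole of $P$ are discs that avoid $\rho$. Moreover,
$$\text{if }X\text{ is a disc, }\rho\notin X\text{ and }P\subseteq X,\text{ then }\widehat P\subseteq X. \tag{5}$$
Indeed, the complement of $X$ is connected, contains $\rho$ and avoids $P$, so it lies in the outside of $P$.

For a non-leaf piece $P$, call its children and its holes *blocks*. The blocks partition $\widehat P$. For each child $P_a$, (5) gives $\widehat{P_a}\subseteq\widehat P$. Every other block is connected and avoids $P_a$, so each hole of $P_a$ is a union of blocks.

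Order the children by nondecreasing number of blocks in $\widehat{P_a}$. If $P_i$ lies in a hole $K$ of $P_a$, then (5) gives $\widehat{P_i}\subseteq K\subsetneq\widehat{P_a}$, so $i<a$. Therefore
$$\text{every hole of }P_a\text{ is disjoint from }P_a\cup P_{a+1}\cup\dots\cup P_r. \tag{6}$$

Using this order, define the procedure $\mathrm{Solve}(P)$:

1. If $|P|=1$, return.
2. For $a=1,\dots,r$: call $\mathrm{Merge}(K)$ for each hole $K$ of $P_a$, and then call $\mathrm{Solve}(P_a)$.
3. Call $\mathrm{Merge}(\widehat P)$.

Initially every node is a clean face whose table is the $3\times3$ zero matrix. Only Merge changes $R$. So between calls to Merge, all faces are clean and have tables.

**Lemma 12.** Suppose that each node of $P$ is a singleton face and each hole of $P$ is a face. Then all calls made by $\mathrm{Solve}(P)$ are valid, and they make $\widehat P$ a face without changing the faces outside it. Excluding recursive calls, a non-leaf piece takes $O(|P|+B(P)^2)$ time.

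*Proof.* We use induction on the tree. A singleton piece has no holes, since $H$ is 2-connected, so there is nothing to do.

*Validity.* For a non-leaf piece we prove the following invariant at the start of iteration $a$, for $a=1,\dots,r+1$.

> The set $\widehat P$ is a union of faces. Each node of $P_a\cup\dots\cup P_r$ is a singleton face. Every other face in $\widehat P$ is a hole of $P$ or one of $\widehat{P_1},\dots,\widehat{P_{a-1}}$.

For $a=1$ this is the hypothesis. Assume it for some $a\le r$, and let $K$ be a hole of $P_a$. By (6), any face that meets $K$ is one of the "other" faces in the invariant. Such a face is connected and avoids $P_a$, so it lies inside $K$. Thus the disc $K$ is a union of such faces, and $\mathrm{Merge}(K)$ is valid.

After these merges, $P_a$ satisfies the hypothesis of the lemma. The recursive call makes $\widehat{P_a}$ a face and changes nothing outside it. By (6), the nodes of later children remain singleton faces. This proves the invariant for $a+1$. The invariant for $r+1$ shows that the last merge is valid.

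*Cost of the merges.* Every input face of a merge called directly by $\mathrm{Solve}(P)$ is a hole of $P$ or some $\widehat{P_i}$. Each of these sets is an input to at most one such merge. Indeed, an input used in iteration $a$ becomes a proper subset of the face $\widehat{P_a}$, and faces never split.

The holes of $P$ have at most $\beta(P)$ ports in total, and $\widehat{P_i}$ has at most $\beta(P_i)$ ports. So the port counts of these merges sum to at most $B(P)$. By Lemma 10, their total cost is $O(B(P)^2)$.

*Bookkeeping.* We pass to $\mathrm{Solve}(P)$ pointers to the tables of its holes. We also pass, for each edge of $\delta P$, a label naming the component of $H-P$ at its other end. For $P_0$, this component is always $\{\rho\}$.

From these labels, in $O(|P|)$ time, we build the multigraph $Q$ obtained from $H$ by contracting each block and the outside of $P$, and dropping loops. It is connected and has at most $B(P)$ edges.

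The components of $H-P_a$ correspond to those of $Q-P_a$. One search of $Q$ per child therefore gives the holes of that child as sets of blocks, the labels for its recursive call, and its key in the ordering. The searches and the sorting take $O(B(P)^2)$ time.

To find the inputs of the merges, we keep for each hole of $P$ and each processed child a pointer to the face that contains it. Using and updating these pointers costs $O(B(P))$ per iteration, and there are at most $B(P)$ iterations. ∎

### 5.3 Proof of Theorem 3

Build the decomposition and call $\mathrm{Solve}(P_0)$. The piece $P_0$ has no holes, so Lemma 12 applies. Afterwards $R$ has the two faces $P_0$ and $\{\rho\}$, with three ports each. A call to $\mathrm{Merge}(V(H))$ completes a dismantling in constant time.

By Lemmas 11 and 12, the total time is $O(n\log n)$. This also bounds the total size of the records. Lemma 6 computes $\varphi$ within the same bound, and Lemma 5 gives the required pseudoflow. ∎

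Only additions, subtractions and comparisons are used, so the pseudoflow is integral when $b$ and $c$ are.

## 6. Flows, matchings and shortest paths

### Proof of Theorem 1

Let $M=1+\sum_d c(d)$. Apply Theorem 3 with $b=M$ on $S$, $b=-M$ on $T$, and $b=0$ elsewhere. Since $|\operatorname{out}_f(v)|<M$ for all $v$, every source has excess and every sink has deficit.

Let $Z$ be the set of vertices reachable by residual paths from vertices with excess. It is saturated, contains every vertex with excess, and contains none with deficit. In particular, $S\subseteq Z$ and $T\cap Z=\emptyset$. For $v\notin S\cup T$, we have $\operatorname{out}_f(v)\le0$ if $v\in Z$, and $\operatorname{out}_f(v)\ge0$ otherwise. Every dart leaving $Z$ has $f(d)=c(d)\ge0$, so no dart with positive flow enters $Z$.

We convert $f$ to a flow in the standard way (compare [2]). First cancel the cycles of positive flow, in $O(n\log n)$ time. This preserves all net outflows, and no such cycle crosses the cut. Then take a topological order of the graph of darts with positive flow.

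Scan the vertices of $Z$ in reverse order. If $\operatorname{out}_f(v)<0$, reduce positive flow on darts entering $v$ until $\operatorname{out}_f(v)=0$. The tails of these darts lie in $Z$ and have not yet been scanned, and their net outflows only decrease.

Next scan the vertices outside $Z$ in forward order. If $\operatorname{out}_f(v)>0$, reduce positive flow on darts leaving $v$ until $\operatorname{out}_f(v)=0$. The heads of these darts lie outside $Z$ and have not yet been scanned, and their net outflows only increase.

The scans take linear time. They preserve the capacity constraints and integrality, and change no dart crossing the cut. Afterwards $\operatorname{out}_f$ vanishes outside $S\cup T$. So $f$ is a flow whose value equals the capacity of the cut defined by $Z$. The flow is therefore maximum and the cut is minimum. ∎

### Proof of Corollary 2

**(a)** Direct all edges from the left class to the right class. Attach a new pendant source to each left vertex and a new pendant sink to each right vertex. Give every arc capacity one. The graph stays planar, and an integral maximum flow gives a maximum matching.

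**(b)** We use the duality of [14]. Let $\lambda$ denote the arc lengths, and treat the weakly connected components separately. Report a negative loop if there is one. Otherwise discard loops, and keep only the shortest arc in each set of parallel arcs.

Add each missing reverse arc with length $1+\sum_a|\lambda(a)|$. No negative simple cycle uses an added arc. If two opposite arcs have negative total length, report them as a negative cycle.

We now have a connected plane graph $N$ with a length on each dart. Regard $N$ as the dual of a plane multigraph $G$. For one dart $d$ of each edge of $G$, set $g_0(d)=-\lambda(d^*)$, and extend $g_0$ antisymmetrically. Then
$$c(d)=\lambda(d^*)+g_0(d)$$
is nonnegative on all darts. Apply Theorem 3 with these capacities and with $b=\operatorname{out}_{g_0}$.

Suppose no vertex has excess. Both $b$ and $\operatorname{out}_f$ sum to zero, so $\operatorname{out}_f=b$. By (D2), there is a function $\varphi$ on $V(N)$ with
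$$\varphi(t(\bar d))-\varphi(t(d))=f(d)-g_0(d)\le\lambda(d^*)$$
for all $d$. It can be computed in linear time along a spanning tree of $N$. The reduced lengths $\lambda(uv)+\varphi(u)-\varphi(v)$ are nonnegative. Dijkstra's algorithm on the original arcs then gives the distances in $O(n\log n)$ time.

Suppose instead that some vertex has excess, and let $Z$ be the set reachable from it by residual paths. This set is saturated and contains no vertex with deficit. Hence
$$\sum_{d\text{ leaves }Z}c(d)=\sum_{v\in Z}\operatorname{out}_f(v)<\sum_{v\in Z}b(v)=\sum_{d\text{ leaves }Z}g_0(d).$$
So the arcs $\{d^*:d\text{ leaves }Z\}$ have negative total length. Each face boundary of $G$ leaves $Z$ as often as it enters $Z$, so these arcs have equal in-degree and out-degree at every vertex of $N$. Decompose them into simple directed cycles in linear time. One of these cycles is negative. ∎
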